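\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,bbm,a4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}{Corollary}[theorem]

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\sln}{\operatorname{SL}(n)}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Measurable invariant valuations on convex bodies]{Measurable SL$(n)$ and translation invariant valuations on convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Borel measurable, $\sln$ and translation invariant valuations on convex bodies in $\R^n$ are completely classified. Up to multiples of the Euler characteristic and volume, they are the integrals, with respect to affine surface area, of bounded Borel functions of the affine germ of the boundary. Domination by affine surface area is also established for valuations that are only bounded from one side.
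\end{abstract}

\maketitle

\section{Introduction}

The affine geometry of convex bodies, developed by Blaschke and his school a century ago, studies quantities that are preserved by the \emph{equi-affine} maps $x\mapsto Ax+b$ with $A\in\sln$ and $b\in\R^n$. The basic examples are the Euler characteristic $V_0$, the volume $V_n$ and the affine surface area $\Omega$. All three are \emph{valuations} on the space $\cK^n$ of convex bodies (non-empty compact convex sets) in $\R^n$. This means that
$$\Psi(K)+\Psi(L)=\Psi(K\cup L)+\Psi(K\cap L)$$
whenever $K,L,K\cup L\in\cK^n$. Affine surface area vanishes on polytopes but not on balls, so it is not continuous in the Hausdorff metric. One is therefore led to ask which invariant valuations exist when no continuity is required.

For polytopes the answer is known. Ludwig \& Reitzner \cite{LR17} found all $\sln$ invariant valuations on convex polytopes. Their list shows that the translation invariant and (Borel) \emph{measurable} ones are the linear combinations of $V_0$ and $V_n$. Measurability also suffices for the classification of $\sln$ invariant valuations on polytopes with the origin in the interior, by Haberl \& Parapatits \cite{HP16}, and for Hadwiger's theorem on polytopes, by recent work of Knoerr \cite{Kn}. For general convex bodies, the classification theorems in \cite{HP14,L99,LR99,LR10} assume semicontinuity. Closest to our subject is the theorem of Ludwig \& Reitzner \cite{LR99} (for $n=2$, of Ludwig \cite{L99}): the upper semicontinuous, $\sln$ and translation invariant valuations on $\cK^n$ are the functionals $c_0V_0+c_nV_n+c\,\Omega$ with $c\ge0$.

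In this paper we classify all measurable, $\sln$ and translation invariant valuations on $\cK^n$. They form an infinite-dimensional space, and all the additional valuations are weighted affine surface areas. We assume that $n\ge2$.

A boundary point $x$ of an $n$-dimensional convex body $K$ is \emph{elliptic} if, near $x$, the boundary $\partial K$ is the graph of a function $q(u)+o(|u|^2)$ over a supporting hyperplane at $x$, where $q$ is a positive definite quadratic form. Set $\kappa(K,x)=\det D^2q$ at elliptic points and $\kappa(K,x)=0$ at all other points. The affine surface area measure and the affine surface area of $K$ are
$$\Omega_K(E)=\int_{E\cap\partial K}\kappa(K,x)^{\frac1{n+1}}\,d\cH^{n-1}(x),\qquad \Omega(K)=\Omega_K(\R^n),$$
where $\cH^{n-1}$ is Hausdorff measure. Both vanish if $\dim K<n$.

Call a functional \emph{semibounded} if it is bounded from above or from below on the convex bodies contained in some ball. Non-negative functionals and locally bounded functionals have this property. Our first result shows that affine surface area controls everything that is not visible on polytopes.

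\begin{theorem}\label{th:1}
Let $\Psi:\cK^n\to\R$ be an $\sln$ and translation invariant valuation that is measurable or semibounded. Then there are constants $c_0,c_n\in\R$ and $c\ge0$ such that
$$\big|\Psi(K)-c_0V_0(K)-c_nV_n(K)\big|\le c\,\Omega(K)$$
for every $K\in\cK^n$.
\end{theorem}

\begin{corol}\label{co:hom}
If a non-zero valuation as in Theorem~\ref{th:1} is positively homogeneous, then its degree is $0$, $n(n-1)/(n+1)$ or $n$. It is a multiple of $V_0$ in the first case and of $V_n$ in the last.
\end{corol}

Next, we describe the weights. Let $x$ and $y$ be elliptic points of $K$ and $L$, respectively. We say that $(K,x)$ and $(L,y)$ have the same \emph{affine germ} if there is an equi-affine map $\phi$ with $\phi x=y$ such that $\phi(\partial K)\cap\partial L$ has density one in $\partial L$ at $y$, with respect to $\cH^{n-1}$. An \emph{affine weight} is a bounded Borel function $\zeta:\cK^n\times\R^n\to\R$ that takes the same value on any two pairs with the same affine germ. The following classification is our main result.

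\begin{theorem}\label{th:2}
A functional $\Psi:\cK^n\to\R$ is a measurable, $\sln$ and translation invariant valuation if and only if there are constants $c_0,c_n\in\R$ and an affine weight $\zeta$ such that
\begin{equation}\label{main}
\Psi(K)=c_0V_0(K)+c_nV_n(K)+\int_{\partial K}\zeta(K,x)\,d\Omega_K(x)
\end{equation}
for every $K\in\cK^n$. The constants are unique, and for each $K$ the function $\zeta(K,\cdot)$ is unique up to $\Omega_K$-null sets.
\end{theorem}

\noindent
Formula (\ref{zeta}) below recovers the weight from the valuation.

For an example, let $\beta:(0,\infty)\to\R$ be a bounded Borel function. Put $\zeta(K,x)=\beta(V_n(D))$ if there is an ellipsoid $D$ such that $\partial K\cap\partial D$ has density one in $\partial K$ at $x$, and $\zeta(K,x)=0$ otherwise. This is an affine weight (see Section~\ref{corollaries}). The resulting valuation takes the value $\beta(V_n(D))\,\Omega(D)$ on each ellipsoid $D$, so the space in Theorem~\ref{th:2} is indeed infinite-dimensional.

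Groemer \cite{Gr} showed that continuous valuations on $\cK^n$ satisfy the inclusion-exclusion principle; see \cite{ITV} for a discussion of the role of continuity. For invariant valuations, measurability is enough.

\begin{corol}\label{co:ie}
If $\Psi:\cK^n\to\R$ is a measurable, $\sln$ and translation invariant valuation, then
$$\Psi(K_1\cup\dots\cup K_m)=\sum_{\emptyset\ne I\subseteq\{1,\dots,m\}}(-1)^{|I|-1}\,\Psi\Big(\bigcap_{i\in I}K_i\Big)$$
whenever $K_1,\dots,K_m$ and their union belong to $\cK^n$.
\end{corol}

Very weak continuity assumptions force the weight to be constant. Let $\cK^n_+$ be the set of convex bodies with $C^2$ boundary and positive curvature. We give it the topology of $C^2$ convergence of radial functions about an interior point.

\begin{corol}\label{co:smooth}
Let $\Psi:\cK^n\to\R$ be a measurable, $\sln$ and translation invariant valuation. If the restriction of $\Psi$ to $\cK^n_+$ is upper semicontinuous, or is continuous at a single body, then $\Psi$ is a linear combination of $V_0$, $V_n$ and $\Omega$.
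\end{corol}

\noindent
Semicontinuous functionals on $\cK^n$ are measurable, and $C^2$ convergence implies Hausdorff convergence. So this corollary contains the classification in \cite{LR99}; the sign of the coefficient of $\Omega$ follows by approximating a ball by polytopes. That classification is not used in our proofs.

We remark that the idea of placing many equi-affine copies of a small piece of boundary on one convex body goes back to \cite{L99,LR99}. We use infinitely many copies at once and replace semicontinuity by an automatic countable additivity, which rests on a theorem of Christensen \cite{Ch}. Automatic continuity was applied to valuations in a different way by Ib\'a\~nez Marcos, Tradacete \& Villanueva \cite{ITV}. Estimating affine surface area by sums of powers of volumes is related to Oberlin's affine measures \cite{Ob}. Valuations on convex bodies that are not translation invariant are not treated here.

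\section{Notation and Preliminaries}\label{tools}

Throughout, $\alpha=(n-1)/(n+1)$. We set $\Psi(\emptyset)=0$ and regard $\emptyset$ as an isolated point added to $\cK^n$. The unit ball of $\R^d$ is $B^d$. The closed half-spaces bounded by a hyperplane $H$ are $H^-$ and $H^+$, and $K\cap H^-$ is a \emph{cap} of $K$. A \emph{polyhedron} is an intersection of finitely many closed half-spaces.

A valuation $\Psi$ on the convex bodies in $\R^d$ is \emph{simple} if it vanishes on bodies of dimension less than $d$. Let $\Psi$ be simple and let $g=\sum_ja_j\1_{P_j}$ be a finite linear combination of indicator functions of polyhedra. The hyperplanes defining the $P_j$ cut a given convex body $K$ into $d$-dimensional cells $Z$, and $g$ has a constant value $g_Z$ on the interior of each. Cutting by one hyperplane at a time gives
\begin{equation}\label{cells}
\sum_ja_j\,\Psi(K\cap P_j)=\sum_Zg_Z\,\Psi(Z).
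\end{equation}

We use the following standard facts (see \cite{Hug}, \cite{Lu} and \cite[Section 10.5]{Sch}). The functional $\Omega$ is finite, upper semicontinuous and homogeneous of degree $n\alpha$. For equi-affine $\phi$ we have $\Omega_{\phi K}(\phi E)=\Omega_K(E)$. Where $\partial K$ is the graph of a convex function $f$, the measure $\Omega_K$ is given by $(\det D^2f)^{1/(n+1)}\,du$. Hyperplanes are $\Omega_K$-null sets, and so $\Omega(K\cap P)=\Omega_K(P)$ for every polyhedron $P$.

\begin{lemma}\label{le:same}
Let $K,L\in\cK^n$. Then $\cH^{n-1}$-almost every $x\in\partial K\cap\partial L$ that is elliptic for $K$ is also elliptic for $L$, with the same outer normal and the same form $q$, and $(K,x)$ and $(L,x)$ have the same affine germ.
\end{lemma}

\begin{proof}
If one of the bodies is lower-dimensional, the points in question form a null set. Otherwise, by the theorems of Lebesgue and Aleksandrov, at almost every point of $\partial K\cap\partial L$ this set has density one and both boundaries have second order expansions. Two such expansions coincide if the hypersurfaces agree on a set of density one.
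\end{proof}

The next lemma combines two known theorems.

\begin{lemma}[B\'ar\'any \& Larman; Sch\"utt \& Werner]\label{le:caps}
There is a constant $b_n$ with the following property. For every $n$-dimensional $K\in\cK^n$ and every $\varepsilon>0$, there are caps $C_1,\dots,C_m$ of $K$ of volume at most $\varepsilon$ that cover $\partial K$ and satisfy
$$\sum_{i=1}^m V_n(C_i)^\alpha\le b_n\,\Omega(K)+\varepsilon.$$
\end{lemma}

\begin{proof}
Let $K(t)$ be the union of all caps of $K$ of volume at most $t$. It contains $\partial K$. By the economic cap covering theorem \cite{BL}, for small $t$ the set $K(t)$ is covered by at most $b\,V_n(K(t))/t$ caps of volume at most $b\,t$, where $b$ depends only on $n$. For these caps,
$$\sum_i V_n(C_i)^\alpha\le b^{1+\alpha}\,V_n(K(t))\,t^{-2/(n+1)}.$$
By \cite{SW}, the quantity $V_n(K(t))\,t^{-2/(n+1)}$ converges as $t\to0$ to $\Omega(K)$ times a constant depending only on $n$.
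\end{proof}

Measurability enters through the following lemma. The countable additivity of measurable, finitely additive functions on $2^\N$ is due to Christensen \cite{Ch}. We include a proof, which uses the description of residual sets from \cite{Ta}.

\begin{lemma}\label{le:sigma}
Let $\Psi$ be a valuation on $\cK^n$. Let $L_1,L_2,\dots$ be compact convex subsets of a compact convex set $L$ such that the sets $L\setminus L_k$ are pairwise disjoint. If $\Psi$ is measurable, or bounded from one side on the convex bodies in $L$, then $\sum_k|\Psi(L)-\Psi(L_k)|<\infty$. If $\Psi$ is measurable, then moreover
$$\Psi(L)-\Psi\Big(\bigcap_kL_k\Big)=\sum_k\big(\Psi(L)-\Psi(L_k)\big).$$
\end{lemma}

\begin{proof}
For $I\subseteq\N$, put $L_I=L\cap\bigcap_{k\in I}L_k$ and $\nu(I)=\Psi(L)-\Psi(L_I)$. For disjoint $I$ and $J$, we have $L_I\cup L_J=L$ and $L_I\cap L_J=L_{I\cup J}$. Hence $\nu$ is finitely additive. If $\nu$ is bounded from one side, then passing to complements shows that it is bounded, and so $\sum_k|\nu(\{k\})|<\infty$.

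Now let $\Psi$ be measurable. The map $I\mapsto L_I$ on the Cantor space $2^\N$ is the pointwise limit of the continuous maps $I\mapsto L_{I\cap\{1,\dots,N\}}$. Thus $\nu$ is a Borel function. Let $\varepsilon>0$. There is a non-meager Borel set on which $\nu$ oscillates by less than $\varepsilon$. This set is residual in some basic open set, obtained by prescribing $I\cap\{1,\dots,N\}$. By additivity, there are dense open subsets $G_1\supseteq G_2\supseteq\cdots$ of the space of subsets of $\{N+1,N+2,\dots\}$ such that $\nu$ oscillates by less than $\varepsilon$ on $G=\bigcap_kG_k$.

Split $\{N+1,N+2,\dots\}$ into consecutive finite intervals $N_k$ and choose $X_k\subseteq N_k$ such that $I\cap N_k=X_k$ implies $I\in G_k$. This can be done inductively: there are only finitely many possibilities for $I$ on the earlier intervals, and they can be treated one after another by extending $N_k$ and $X_k$. Every $I$ with $I\cap N_k=X_k$ for infinitely many $k$ then belongs to $G$.

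Let $I$ be contained in the union of the intervals $N_k$ with $k$ even, and let $X$ be the union of the sets $X_k$ with $k$ odd. Both $X$ and $X\cup I$ belong to $G$, so $|\nu(I)|<\varepsilon$. The same holds with the parities exchanged. Hence $|\nu(I)|<2\varepsilon$ for all $I\subseteq\{N+1,N+2,\dots\}$. This implies both assertions.
\end{proof}

\section{Proof of Theorem~\ref{th:1}}\label{pr:1}

By \cite[Theorem 2]{LR17}, the restriction of $\Psi$ to polytopes has the form
$$\Psi(P)=c_0+c_0'(-1)^{\dim P}\1_{\relint P}(0)+\psi\big(V_n(P)\big)+d_0\1_P(0)+\varphi\big(V_n([0,P])\big),$$
where $\psi$ and $\varphi$ solve Cauchy's functional equation and $[0,P]$ is the convex hull of $P$ and the origin. Translating a segment along a line through the origin gives $d_0=0$. Translating a point then gives $c_0'=0$, and translating an $(n-1)$-dimensional simplex gives $\varphi=0$. The function $\psi$ is measurable or bounded from one side on an interval, so it is linear. After subtracting $c_0V_0+c_nV_n$, we may therefore assume in this section that $\Psi$ vanishes on polytopes.

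Let $2\le d\le n$ and $\R^d\subseteq\R^n$. We call $(M,T)$ a \emph{pair} in $\R^d$ if $T\subset\R^d$ is a $d$-dimensional simplex and $M\subseteq T$ is a convex body that contains a facet of $T$. The first lemma reduces arbitrary bodies to pairs. It uses the signed decomposition of Lawrence and Varchenko (see \cite{La}).

\begin{lemma}\label{le:signed}
There are constants $N$ and $b$, depending only on $d$, with the following property. For every $d$-dimensional convex body $K\subset\R^d$, there are signs $\epsilon_1,\dots,\epsilon_N$ and $d$-dimensional simplices $T_1,\dots,T_N$, each having a facet in $K$ and volume at most $b\,V_d(K)$, such that $\sum_j\epsilon_j\1_{T_j}=1$ almost everywhere on $K$.
\end{lemma}

\begin{proof}
By John's theorem, we may assume that $B^d\subseteq K\subseteq dB^d$. So it suffices to find one finite family of simplices, each with a facet in $B^d$, for which the identity holds almost everywhere on $dB^d$.

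Dissect $\R^d$ into simplicial cones of small angular diameter $\eta$. Let $C$ be one of them, generated by unit vectors $u_1,\dots,u_d$. Put $v_0=0$ and $v_i=(2d+i)u_i$, and let $S$ be the simplex with these vertices. For small $\eta$ we have $C\cap dB^d\subseteq S\subset C$, and the linear function $h=\langle\cdot,u_1\rangle$ satisfies $0=h(v_0)<h(v_1)<\dots<h(v_d)$. Moreover, each line through two of the points $v_i$ meets $\{h=0\}$ in $B^d$, since the points of intersection tend to the origin uniformly as $\eta\to0$.

Let $\lambda_0,\dots,\lambda_d$ be the barycentric coordinates with respect to $S$, and set
\begin{align*}
C_i&=\{\lambda_j\ge0\text{ for }j<i,\ \lambda_j\le0\text{ for }j>i\},\\
A_i&=\{\lambda_j>0\text{ for }j<i,\ \lambda_j<0\text{ for }j\ge i\}.
\end{align*}
Almost everywhere, $\1_{C_i}=\1_{A_i}+\1_{A_{i+1}}$. Since $A_0=\emptyset$ and $A_{d+1}=\inte S$, this gives $\1_S=\sum_{i=0}^d(-1)^{d-i}\1_{C_i}$ almost everywhere.

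The set $C_i$ is a simplicial cone with apex $v_i$. Its edges lie on the lines joining $v_i$ to the other vertices, and $h$ decreases along each edge. Hence $C_i\cap\{h\ge0\}$ is a point for $i=0$, and it is a simplex with a facet in $B^d$ for $i\ge1$. We restrict the identity to $\{h\ge0\}$, which contains $S$, and sum over all cones $C$.
\end{proof}

\begin{lemma}\label{le:pack}
There is $\varepsilon>0$ such that $\sum_k|\Psi(M_k)|<\infty$ for every sequence of pairs $(M_k,T_k)$ in $\R^d$ with $\sum_kV_d(T_k)^{(d-1)/(d+1)}\le\varepsilon$.
\end{lemma}

\begin{proof}
First, we construct a convex body with infinitely many disjoint simplicial caps of prescribed volumes. Write the points of $\R^d$ as $(u,y)$ with $u\in\R^{d-1}$. Let $w_1,\dots,w_d$ be the vertices of a regular simplex inscribed in the unit sphere of $\R^{d-1}$, and set
$$G=\{y\ge|u|^2\},\qquad S=\{y\ge1+\max_j\langle w_j,u\rangle\},\qquad T=S\cap\{y\le1+1/d\}.$$
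Since $|u|/(d-1)\le\max_j\langle w_j,u\rangle\le|u|$, we have $|u|<1$ on the simplex $T$ and $|u|<2$ on $G\setminus S$. In particular, $T\subset G$. The affine maps
$$\gamma_{z,r}(u,y)=\big(z+ru,\ |z|^2+2r\langle z,u\rangle+r^2y\big)$$
preserve $G$ and have determinant $r^{d+1}$.

Given volumes $v_k>0$, define $r_k$ by $r_k^{d+1}V_d(T)=v_k$. If $\sum_kv_k^{(d-1)/(d+1)}$ is small enough, then so is $\sum_kr_k^{d-1}$, and there are pairwise disjoint balls $z_k+2r_kB^{d-1}$ in $B^{d-1}$. (Enclose the balls in dyadic cubes and pack these in order of decreasing size.) With $\gamma_k=\gamma_{z_k,r_k}$, put
$$L=G\cap\{y\le3\}\cap\bigcap_k\gamma_kS.$$
Both $\gamma_kT$ and $G\setminus\gamma_kS$ lie over the $k$th ball. Hence the simplices $\gamma_kT$ are pairwise disjoint caps $L\cap H_k^-$ of $L$, and they have volumes $v_k$. By a fixed dilation, which changes only the smallness condition, we can place $L$ in any prescribed ball about the origin. In the semibounded case, we choose a ball on which $\Psi$ is bounded from one side.

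Now take $v_k=V_d(T_k)$. There is an equi-affine map $\phi_k$ of $\R^n$ that takes $T_k$ onto $L\cap H_k^-$ and a facet contained in $M_k$ onto $L\cap H_k$. (To adjust the orientation, exchange two vertices of that facet.) The set
$$L_k=(L\cap H_k^+)\cup\phi_kM_k$$
is convex, because a segment joining its two parts crosses $H_k$ at a point of $L\cap H_k$, which belongs to both. The valuation property gives
$$\Psi(L)-\Psi(L_k)=\Psi(\phi_kT_k)-\Psi(\phi_kM_k)=-\Psi(M_k).$$
The sets $L\setminus L_k$ are pairwise disjoint, so Lemma~\ref{le:sigma} applies.
\end{proof}

\begin{lemma}\label{le:volume}
The valuation $\Psi$ is simple, and there are $b,v>0$ such that $|\Psi(K)|\le b\,V_n(K)^\alpha$ for all $K\in\cK^n$ with $V_n(K)\le v$.
\end{lemma}

\begin{proof}
Bodies of dimension at most one are polytopes. Let $2\le d<n$, and assume that $\Psi$ vanishes in dimensions less than $d$. Every affine bijection of $\R^d$ extends to an equi-affine map of $\R^n$. So we may apply Lemma~\ref{le:pack} to rapidly shrinking copies of a single pair $(M,T)$ in $\R^d$, and all terms of the series are equal to $|\Psi(M)|$. Thus $\Psi(M)=0$. By Lemma~\ref{le:signed} and (\ref{cells}), every $d$-dimensional body $K\subset\R^d$ satisfies
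\begin{equation}\label{pairs}
\Psi(K)=\sum_{j=1}^N\epsilon_j\,\Psi(K\cap T_j),
\end{equation}
where each $(K\cap T_j,T_j)$ is a pair. Hence $\Psi(K)=0$. By induction, $\Psi$ is simple.

Consequently (\ref{pairs}) also holds for $d=n$. It remains to show that $|\Psi(M)|/V_n(T)^\alpha$ is bounded for all pairs $(M,T)$ in $\R^n$ with $V_n(T)$ sufficiently small. If this fails, there are pairs $(M_j,T_j)$ with
$$V_n(T_j)^\alpha\le2^{-j}\varepsilon\quad\text{ and }\quad|\Psi(M_j)|\ge2^jV_n(T_j)^\alpha,$$
where $\varepsilon$ is from Lemma~\ref{le:pack}. Form a sequence in which the $j$th pair occurs $m_j=\lfloor2^{-j}\varepsilon\,V_n(T_j)^{-\alpha}\rfloor$ times. Then $\sum_jm_jV_n(T_j)^\alpha\le\varepsilon$, whereas $m_j|\Psi(M_j)|\ge\varepsilon/2$ for every $j$. This contradicts Lemma~\ref{le:pack}.
\end{proof}

To complete the proof of Theorem~\ref{th:1}, let $K$ be $n$-dimensional and $0<\varepsilon\le v$. Take the caps $C_i=K\cap H_i^-$ from Lemma~\ref{le:caps} and put $Q=H_1^+\cap\dots\cap H_m^+$. The interior of $Q$ is connected and misses $\partial K$. So $K\cap Q$ is a polytope or has no interior points, and $\Psi(K\cap Q)=0$. Cutting off the caps one after another, we obtain
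$$|\Psi(K)|\le\sum_{i=1}^m\big|\Psi(C_i\cap H_1^+\cap\dots\cap H_{i-1}^+)\big|\le b\sum_{i=1}^mV_n(C_i)^\alpha\le b\,\big(b_n\Omega(K)+\varepsilon\big).$$
Letting $\varepsilon\to0$ proves the theorem.

\section{Proof of Theorem~\ref{th:2}}\label{pr:2}

First, we verify that the functionals in (\ref{main}) have the stated properties. Let $\zeta$ be an affine weight. Put $g_K=\zeta(K,\cdot)\,\kappa(K,\cdot)^{1/(n+1)}$ and $\Phi(K)=\int g_K\,d\cH^{n-1}$. The invariance of $\Phi$ follows from that of $\zeta$ and $\Omega_K$.

For each polyhedron $P$, the map $K\mapsto K\cap P$ is Borel \cite[Section 12.2]{SWeil}. Hence $K\mapsto\Omega_K(P)=\Omega(K\cap P)$ is measurable. By the monotone class theorem, $K\mapsto\Omega_K$ is a Borel kernel, and so $\Phi$ is measurable.

Let $K_1,\dots,K_m$ be convex bodies with convex union $K$. Write $K_I=\bigcap_{i\in I}K_i$ for $I\ne\emptyset$, and $K_\emptyset=K$. We claim that
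\begin{equation}\label{inex}
\sum_{I\subseteq\{1,\dots,m\}}(-1)^{|I|}\,g_{K_I}(x)=0
\end{equation}
for $\cH^{n-1}$-almost every $x$. This is clear if $x$ is elliptic for none of the $K_I$. Otherwise, by Lemma~\ref{le:same}, we may assume that $x$ is elliptic for every $K_I$ with $x\in\partial K_I$, and that the outer normal and the value $g_{K_I}(x)$ are the same for all these bodies. If $x$ is interior to no $K_i$, then all $K_i$ containing $x$ lie in one half-space with $x$ on its boundary, and so $x\notin\inte K$. Thus $x\in\inte K$ if and only if $x\in\bigcup_i\inte K_i$. It follows that
$$\sum_I(-1)^{|I|}\1_{\partial K_I}(x)=\sum_I(-1)^{|I|}\1_{K_I}(x)-\sum_I(-1)^{|I|}\1_{\inte K_I}(x)=0,$$
which proves (\ref{inex}). Taking $m=2$ and integrating shows that $\Phi$ is a valuation.

Conversely, let $\Psi$ be a measurable, $\sln$ and translation invariant valuation. By Theorem~\ref{th:1}, after subtracting $c_0V_0+c_nV_n$ we may assume that $|\Psi|\le c\,\Omega$. Fix $K\in\cK^n$. For a finite linear combination $g=\sum_ja_j\1_{P_j}$ of indicator functions of polyhedra, (\ref{cells}) gives
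$$\Big|\sum_ja_j\Psi(K\cap P_j)\Big|\le c\sum_Z|g_Z|\,\Omega(Z)=c\int|g|\,d\Omega_K.$$
So the sum on the left defines a bounded linear functional on a subspace of $L^1(\Omega_K)$. Hence there is a Borel function $\xi_K$ with $|\xi_K|\le c$ such that the signed measure $\mu_K=\xi_K\,\Omega_K$ satisfies
\begin{equation}\label{measure}
\mu_K(P)=\Psi(K\cap P)\quad\text{ for every polyhedron }P.
\end{equation}
This property determines $\mu_K$. We set $\mu_\emptyset=0$.

The main step is to show that $\mu_K$ and $\mu_L$ agree on $\partial K\cap\partial L$. This does not follow directly from the valuation property, since $\partial K\cap\partial L$ can be nowhere dense in $\partial K$ and still have positive measure.

\begin{lemma}\label{le:restrict}
Let $P_1,P_2,\dots$ be polyhedra such that the sets $K\setminus P_k$ are pairwise disjoint, and let $K'=K\cap\bigcap_kP_k$. Then $\mu_{K'}$ is the restriction of $\mu_K$ to $K'$.
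\end{lemma}

\begin{proof}
Let $P$ be a polyhedron. Lemma~\ref{le:sigma}, applied to $K\cap P$ and the sets $K\cap P\cap P_k$, gives
$$\mu_K(P)-\mu_{K'}(P)=\sum_k\mu_K(P\setminus P_k)=\mu_K(P\setminus K').$$
Hence $\mu_{K'}(P)=\mu_K(P\cap K')$.
\end{proof}

\begin{lemma}\label{le:local}
If $K,L\in\cK^n$, then $\mu_K(E)=\mu_L(E)$ for every Borel set $E\subseteq\partial K\cap\partial L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:same} and inner regularity, we may assume that $E$ is compact and non-empty, and that each $a\in E$ is elliptic for both bodies with the same outer normal. Then $K$ and $L$ contain a common ball with $a$ on its boundary. So $M=K\cap L$ has a unique supporting hyperplane at $a$. This hyperplane supports $K$ and meets $K$ only in $a$. By symmetry, it suffices to show that $\mu_K(E)=\mu_M(E)$.

Let $x\in K\setminus(E\cup\inte M)$, and let $p$ be the point of $M$ nearest to $x$. Choose an outer unit normal $w$ of $M$ at $p$ with $\langle x-p,w\rangle\ge0$. The corresponding supporting hyperplane contains no point $a\in E$, since otherwise $a$ would be the only point of $K$ in $\{\langle\cdot-p,w\rangle\ge0\}$. Hence there is $0<\delta\le\dist(x,E)$ such that the half-space
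$$H_x^-=\{\langle\cdot-p,w\rangle\ge-\delta\}$$
misses $E$. It contains $x$ in its interior.

Suppose that $x$ runs through a sequence converging to $a\in E$. Then $p\to a$ and $\delta\to0$, and $w$ converges to the outer normal of $M$ at $a$. So the caps $K\cap H_x^-$ converge to $\{a\}$. By the compactness of $E$, the cap $K\cap H_x^-$ lies in any prescribed neighborhood of $E$ once $\dist(x,E)$ is small enough.

For each integer $k$, cover the compact set
$$\{x\in K\setminus\inte M:\ 2^{-k-1}\le\dist(x,E)\le2^{-k}\}$$
by the interiors of finitely many half-spaces $H_x^-$, with $x$ taken from this set. Altogether we obtain a sequence $H_1^-,H_2^-,\dots$ whose interiors cover $K\setminus(E\cup\inte M)$. (If the sequence is finite, we add half-spaces that miss $K$.) Each cap $C_j=K\cap H_j^-$ has positive distance from $E$, and every neighborhood of $E$ contains all but finitely many of these caps. Thus each $C_j$ meets only finitely many others.

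We can therefore choose $0=j_0<j_1<\cdots$ such that $C_j\cap C_l=\emptyset$ whenever $j\le j_k$ and $l>j_{k+1}$. The polyhedra
$$P_k=\bigcap_{j_{k-1}<j\le j_k}H_j^+$$
then satisfy $(K\setminus P_k)\cap(K\setminus P_l)=\emptyset$ for $|k-l|\ge2$. Apply Lemma~\ref{le:restrict} to $K$ and the $P_k$ with $k$ odd, and then to the resulting body and the $P_k$ with $k$ even. This shows that $\mu_D$ is the restriction of $\mu_K$ to $D=K\cap\bigcap_kP_k$.

By construction, $E\subseteq D\subseteq M$, so we also have $D=M\cap\bigcap_kP_k$. The same two steps show that $\mu_D$ is the restriction of $\mu_M$ to $D$. Hence $\mu_K(E)=\mu_D(E)=\mu_M(E)$.
\end{proof}

It remains to choose the densities $\xi_K$ simultaneously for all $K$. For a cap $C$ of a solid paraboloid, the number $a_n=\Omega(C)/V_n(C)^\alpha$ depends only on $n$, since any two such caps are affinely equivalent. If $K$ is $n$-dimensional and has a unique supporting hyperplane at $x\in\partial K$, let $C_t(K,x)$ be the cap of height $t$ parallel to this hyperplane and containing $x$. Define
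\begin{equation}\label{zeta}
\zeta(K,x)=\limsup_{t\to0}\frac{\Psi\big(C_t(K,x)\big)}{a_n\,V_n\big(C_t(K,x)\big)^\alpha}.
\end{equation}
For all other pairs, put $\zeta(K,x)=0$. The following lemma gives the representation (\ref{main}).

\begin{lemma}\label{le:weight}
The function $\zeta$ is an affine weight, and $\zeta(K,\cdot)=\xi_K$ holds $\Omega_K$-almost everywhere for every $K\in\cK^n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:volume}, $\zeta$ is bounded. The pairs to which (\ref{zeta}) applies form a Borel set, on which $C_t(K,x)$ depends continuously on $(K,x)$. By (\ref{measure}), and since hyperplanes are null sets, the quotient in (\ref{zeta}) is continuous in $t$. So the upper limit may be taken over rational $t$, and $\zeta$ is a Borel function. Equi-affine maps only rescale the parameter $t$, so $\zeta(\phi K,\phi x)=\zeta(K,x)$.

Write a part of $\partial K$ as the graph of a convex function $f$, and put $h=(\det D^2f)^{1/(n+1)}$. Let $x$ be an elliptic point that lies over a Lebesgue point of both $h$ and $\xi_Kh$. After rescaling by $t^{-1/2}$, the projections of the caps $C_t=C_t(K,x)$ converge to an ellipsoid. Therefore $\Psi(C_t)/\Omega(C_t)\to\xi_K(x)$, and comparison with the osculating paraboloid gives $\Omega(C_t)/V_n(C_t)^\alpha\to a_n$. Hence $\zeta(K,x)=\xi_K(x)$ for $\Omega_K$-almost every $x$.

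Finally, let $x$ be elliptic for $K$ and $L$, and suppose that $\partial K\cap\partial L$ has density one at $x$. We have to show that $\zeta(K,x)=\zeta(L,x)$. As in Lemma~\ref{le:same}, the two boundaries are graphs over a common tangent plane of convex functions $f$ and $g$ with the same expansion $q(u)+o(|u|^2)$. So the volumes of $C_t(K,x)$ and $C_t(L,x)$ are asymptotically equal, and their $\alpha$th powers are of order $\rho^{n-1}$, where $\rho=\sqrt t$. Both caps lie over a ball $U$ of radius $O(\rho)$ about $x$. The set $W=U\cap\{f\ne g\}$ has measure $|W|=o(\rho^{n-1})$. By (\ref{measure}) and Lemma~\ref{le:local},
$$\big|\Psi(C_t(K,x))-\Psi(C_t(L,x))\big|\le c\int_W\Big((\det D^2f)^{\frac1{n+1}}+(\det D^2g)^{\frac1{n+1}}\Big)\,du.$$

The pointwise Laplacian of $f$ is dominated by the distributional Laplacian, which is a non-negative measure. Testing the latter against a bump function at scale $\rho$ and using $f(u)=O(|u|^2)$ gives $\int_U\Delta f\,du=O(\rho^{n-1})$. Since $\det D^2f\le(\Delta f)^{n-1}$, H\"older's inequality yields
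$$\int_W(\det D^2f)^{\frac1{n+1}}\,du\le|W|^{1-\alpha}\Big(\int_U\Delta f\,du\Big)^{\alpha}=o(\rho^{n-1}).$$
The same estimate holds for $g$. So the difference of the two quotients in (\ref{zeta}) tends to zero, and $\zeta(K,x)=\zeta(L,x)$.
\end{proof}

For the uniqueness, note that $c_0$ and $c_n$ are determined by the values on polytopes. Once these terms are subtracted, any weight $\zeta$ representing $\Psi$ satisfies $\Psi(K\cap P)=\int_P\zeta(K,\cdot)\,d\Omega_K$ for all polyhedra $P$. Hence $\zeta(K,\cdot)\,\Omega_K=\mu_K$. This completes the proof of Theorem~\ref{th:2}.

\section{Proofs of the Corollaries}\label{corollaries}

For Corollary~\ref{co:hom}, let $\Psi$ be homogeneous of degree $r$. Evaluation on polytopes shows that $c_0=0$ unless $r=0$, and that $c_n=0$ unless $r=n$. So $\Phi=\Psi-c_0V_0-c_nV_n$ is also homogeneous of degree $r$. Theorem~\ref{th:1} gives $\lambda^r|\Phi(K)|\le c\,\lambda^{n\alpha}\Omega(K)$ for all $\lambda>0$. Thus $\Phi=0$ unless $r=n\alpha$.

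Corollary~\ref{co:ie} follows from Theorem~\ref{th:2} by integrating (\ref{inex}), since $V_0$ and $V_n$ satisfy the inclusion-exclusion principle.

For Corollary~\ref{co:smooth}, we may assume that $\Psi(K)=\int\zeta(K,\cdot)\,d\Omega_K$, because $V_0$ and $V_n$ are continuous. We use the following local modification. Let $K\in\cK^n_+$ and $x\in\partial K$. Let $\Sigma$ be a $C^2$ hypersurface of positive curvature and $y\in\Sigma$. There is an equi-affine map that takes $y$ to $x$ and makes $\Sigma$ agree with $\partial K$ to second order at $x$. Write $\partial K$ and the image of $\Sigma$ as graphs of $f$ and $g$ over the tangent plane. For $0<\varepsilon<1$, choose a smooth function $\chi$ that is supported in $\{|u|<1\}$ and equals one on $\{|u|\le1-\varepsilon\}$. Put
\begin{equation}\label{patch}
f_r(u)=f(u)+\chi(u/r)\big(g(u)-f(u)\big).
\end{equation}
Then $f_r\to f$ in $C^2$ as $r\to0$. So for small $r$, replacing $f$ by $f_r$ gives a body in $\cK^n_+$. In particular, a neighborhood of $y$ in $\Sigma$ lies on the boundary of a body in $\cK^n_+$.

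A convex function agrees with a $C^2$ function outside a set of arbitrarily small measure \cite{Al,Im}. Hence, for every $K\in\cK^n$, countably many boundaries of bodies in $\cK^n_+$ cover $\Omega_K$-almost all of $\partial K$. By Lemma~\ref{le:same}, it therefore suffices to show that $\zeta(K,\cdot)$ is almost everywhere equal to one and the same constant for all $K\in\cK^n_+$.

Let $K,L\in\cK^n_+$, let $y\in\partial L$ be a Lebesgue point of $\zeta(L,\cdot)$, and put $s=\zeta(L,y)$. We claim that if the restriction of $\Psi$ to $\cK^n_+$ is upper semicontinuous at $K$, then
\begin{equation}\label{lower}
\zeta(K,\cdot)\ge s\quad\text{ almost everywhere.}
\end{equation}
If not, there are $\delta>0$ and a set $E\subseteq\partial K$ of positive measure that consists of Lebesgue points $x$ with $\zeta(K,x)\le s-2\delta$. For $x\in E$, apply (\ref{patch}) with $\Sigma=\partial L$, and let $U_{x,r}$ be the part of the graph of $f$ over $\{|u|\le r\}$. The weight of the modified body agrees almost everywhere with that of $K$ outside the patch, and with that of the image of $L$ over $\{|u|\le(1-\varepsilon)r\}$. So $\Psi$ changes by
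$$\big(s-\zeta(K,x)+O(\varepsilon)+o(1)\big)\,\Omega_K(U_{x,r})\qquad(r\to0),$$
where the constant in $O(\varepsilon)$ depends only on $n$ and $\sup|\zeta|$. Fix $\varepsilon$ so small that, for each $x\in E$, this is at least $\delta\,\Omega_K(U_{x,r})$ for all sufficiently small $r$.

By Vitali's covering theorem, there are finitely many disjoint such patches, with total $\Omega_K$-measure at least $\Omega_K(E)/2$, on which the modifications are as small in $C^2$ as we please. Making these modifications simultaneously, we obtain bodies $K_j\to K$ in $\cK^n_+$ with $\Psi(K_j)\ge\Psi(K)+\delta\,\Omega_K(E)/2$. This contradiction proves (\ref{lower}).

If the restriction of $\Psi$ is upper semicontinuous everywhere, we use (\ref{lower}) for all $K$ and $L$. If it is continuous at $K$, we use (\ref{lower}) for $\Psi$ and $-\Psi$ and all $L$. In both cases the weight is constant, which proves Corollary~\ref{co:smooth}.

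Finally, we justify the example following Theorem~\ref{th:2}. The boundaries of two different ellipsoids meet in a null set, so for given $(K,x)$ there is at most one admissible ellipsoid $D$. The admissible triples $(K,x,D)$ with $\dim K=n$ and $x\in\partial K$ form a Borel set, since the measures $\cH^{n-1}|_{\partial K}$ depend weakly continuously on such $K$. By the Lusin--Souslin theorem \cite[Theorem 15.1]{Ke}, $D$ is a Borel function of $(K,x)$ on a Borel domain. The intersection of two sets of density one again has density one, so $V_n(D)$ depends only on the affine germ. Hence $\zeta$ is an affine weight.

\begin{thebibliography}{99}

\bibitem{Al} G.~Alberti, \emph{On the structure of singular sets of convex functions}, Calc. Var. Partial Differential Equations \textbf{2} (1994), 17--27.

\bibitem{BL} I.~B\'ar\'any and D.~G.~Larman, \emph{Convex bodies, economic cap coverings, random polytopes}, Mathematika \textbf{35} (1988), 274--291.

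\bibitem{Ch} J.~P.~R.~Christensen, \emph{Borel structures and a topological zero-one law}, Math. Scand. \textbf{29} (1971), 245--255.

\bibitem{Gr} H.~Groemer, \emph{On the extension of additive functionals on classes of convex sets}, Pacific J. Math. \textbf{75} (1978), 397--410.

\bibitem{HP14} C.~Haberl and L.~Parapatits, \emph{The centro-affine Hadwiger theorem}, J. Amer. Math. Soc. \textbf{27} (2014), 685--705.

\bibitem{HP16} C.~Haberl and L.~Parapatits, \emph{Moments and valuations}, Amer. J. Math. \textbf{138} (2016), 1575--1603.

\bibitem{Hug} D.~Hug, \emph{Contributions to affine surface area}, Manuscripta Math. \textbf{91} (1996), 283--301.

\bibitem{ITV} J.~S.~Ib\'a\~nez Marcos, P.~Tradacete and I.~Villanueva, \emph{Non-continuous valuations on convex bodies and a new characterization of volume}, arXiv:2512.06745.

\bibitem{Im} S.~A.~Imomkulov, \emph{Twice differentiability of subharmonic functions}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{56} (1992), 877--888.

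\bibitem{Ke} A.~S.~Kechris, \emph{Classical Descriptive Set Theory}, Springer, New York, 1995.

\bibitem{Kn} J.~Knoerr, \emph{Rigid motion invariant valuations on polytopes}, arXiv:2608.19110.

\bibitem{La} J.~Lawrence, \emph{Polytope volume computation}, Math. Comp. \textbf{57} (1991), 259--271.

\bibitem{L99} M.~Ludwig, \emph{A characterization of affine length and asymptotic approximation of convex discs}, Abh. Math. Sem. Univ. Hamburg \textbf{69} (1999), 75--88.

\bibitem{LR99} M.~Ludwig and M.~Reitzner, \emph{A characterization of affine surface area}, Adv. Math. \textbf{147} (1999), 138--172.

\bibitem{LR10} M.~Ludwig and M.~Reitzner, \emph{A classification of $\sln$ invariant valuations}, Ann. of Math. (2) \textbf{172} (2010), 1219--1267.

\bibitem{LR17} M.~Ludwig and M.~Reitzner, \emph{$\sln$ invariant valuations on polytopes}, Discrete Comput. Geom. \textbf{57} (2017), 571--581.

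\bibitem{Lu} E.~Lutwak, \emph{Extended affine surface area}, Adv. Math. \textbf{85} (1991), 39--68.

\bibitem{Ob} D.~M.~Oberlin, \emph{Affine dimension: measuring the vestiges of curvature}, Michigan Math. J. \textbf{51} (2003), 13--26.

\bibitem{Sch} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second expanded edition, Cambridge University Press, Cambridge, 2014.

\bibitem{SWeil} R.~Schneider and W.~Weil, \emph{Stochastic and Integral Geometry}, Springer, Berlin, 2008.

\bibitem{SW} C.~Sch\"utt and E.~Werner, \emph{The convex floating body}, Math. Scand. \textbf{66} (1990), 275--290.

\bibitem{Ta} M.~Talagrand, \emph{Compacts de fonctions mesurables et filtres non mesurables}, Studia Math. \textbf{67} (1980), 13--43.

\end{thebibliography}

\end{document}
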